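\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[authoryear,round]{natbib}
\newenvironment{proof}{{\noindent\bf Proof.}}{\hfill $\Box$ \medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\ent}{\operatorname{ent}}

\begin{document}

\title{\large\bf Strong stationary solutions and the hydrodynamic limit\\ for gradient interfaces with hard constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Langevin dynamics of a gradient interface on $\Z^d$ is considered for a general convex potential, which may be flat, nonsmooth or infinite. For each admissible tilt there is exactly one stationary gradient process, and it is a function of the past of the noise. On the torus, the diffusively rescaled interface converges to the gradient flow of the surface tension, with no entropy assumption on the initial data. The theorems of Funaki and Spohn therefore hold without ellipticity or smoothness. In particular, they hold for Lipschitz surfaces and for the dynamical bead model.

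\vspace{.1in}
\noindent{\bf Key words:} gradient interface, strong solution, one force--one solution, reflecting Brownian motion, bead model, Gibbs measure, hydrodynamic limit

\vspace{.1in}
\noindent{\bf MSC 2020 Subject Classification:} Primary: 60K35. Secondary: 60H10, 82C24.
\end{abstract}

\section{Introduction and main theorems}

A gradient interface is a field of heights on $\Z^d$. Each height is driven by its own Brownian motion and interacts with its neighbors through a potential of the height differences. \citet{FS97} proved the two basic theorems for this model. The tempered, translation ergodic stationary states are Gibbs measures, one for each tilt, and on the diffusive scale the interface follows the gradient flow of its surface tension, as proposed by \citet{Spo93}. They assume that the second derivative of the potential is bounded above and bounded away from zero. We prove both theorems for general convex potentials, including those that impose hard constraints.

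The hydrodynamic limit has since been made quantitative by \citet{AD24}. It has been extended to degenerate convex potentials with polynomial growth by \citet{Dar24}, and to certain nonconvex perturbations by \citet*{DNV19}. All of these potentials are finite and smooth. With hard constraints, there is the one-dimensional theory of hard rods \citep{Ros84} and the static theory of \citet{She05}. Recently \citet*{CGT26} introduced the dynamical bead model, a planar system of interlaced Brownian particles that interact only by reflection. They construct it for almost every initial condition under the bead measures of \citet{Bou09} and compute its diffusivity in equilibrium. To our knowledge, neither uniqueness of the stationary state nor a hydrodynamic limit was known for this model, or for any gradient dynamics with reflection in dimension $d\geq2$.

Let ${\bf e}_1,\ldots,{\bf e}_d$ be the unit vectors. The edge $e=(x,i)$ joins $x$ to $x+{\bf e}_i$, and
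\[\nabla\phi(x,i)=\phi(x+{\bf e}_i)-\phi(x),\qquad \dv A(x)=\sum_i\big(A(x,i)-A(x-{\bf e}_i,i)\big).\]
The following is assumed throughout.

\begin{condition}\label{cnd}
For $i=1,\ldots,d$, $V_i:\R\to(-\infty,\infty]$ is convex and lower semicontinuous, the interior $I_i$ of $\{V_i<\infty\}$ is nonempty, and $V_i$ is not an affine function on all of $\R$.
\end{condition}

The set of admissible tilts is $U=I_1\times\cdots\times I_d$. We write $\ell_u(x)=u\cdot x$, and for $e=(x,i)$ we write $V_e,I_e,u_e$ for $V_i,I_i,u_i$. If the potentials are smooth, the dynamics is
\begin{equation}\label{sde}
d\phi_t=\tfrac12\dv dA_t+dW_t,\qquad dA_t(e)=V_e'(\eta_t(e))\,dt,\qquad \eta_t=\nabla\phi_t.
\end{equation}

\begin{example}\label{bead}{\rm
If each $V_i$ is zero on $[-1,1]$ and infinite elsewhere, then $\phi$ is a Lipschitz surface. If $d=2$ and each $V_i$ is zero on $[0,\infty)$ and infinite elsewhere, then $\phi$ increases in both coordinates and $U=(0,\infty)^2$. Regard $\phi(x)$ as the position of a bead on line $x_1-x_2$. The constraint says that the beads on neighboring lines interlace. With $-A$ the collision local times, this is the dynamical bead model. \hfill$\Box$}
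\end{example}

In general, the second equation in (\ref{sde}) has to be read as an inclusion.

\begin{definition}\label{soldef}
A {\em solution} is a triple $(\phi,A,W)$ of families of continuous processes indexed by $t\in\R$ with the following properties. The $W(x)$ are independent two-sided standard Brownian motions, each $A(e)$ has locally finite variation, and $d\phi=\frac12\dv dA+dW$. With $\eta=\nabla\phi$, the function $V_e(\eta_t(e))$ is locally integrable in $t$, and as measures on $\R$,
\begin{equation}\label{vi}
(z-\eta_t(e))\,dA_t(e)\leq\big(V_e(z)-V_e(\eta_t(e))\big)\,dt,\qquad z\in I_e.
\end{equation}
The solution is {\em stationary} if the law of $(\eta,dA,dW)$ is invariant under the translations of $\Z^d\times\R$, and $E|\eta_0(e)|$ and $E|dA(e)|([0,1])$ are finite. Its {\em tilt} is the almost sure limit of the spatial averages of $(\eta_0(x,1),\ldots,\eta_0(x,d))$. It is {\em strong} if $\eta_t$ and $A_t-A_s$, $s\leq t$, are measurable with respect to ${\cal W}_t$, the completed $\sigma$-algebra generated by the increments of $W$ before time $t$.
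\end{definition}

Apply the Lebesgue decomposition to (\ref{vi}) for rational $z$. The inequality says that the density of the absolutely continuous part of $dA(e)$ lies in the subdifferential $\partial V_e(\eta_t(e))$. It also says that the singular part is a nonpositive measure on $\{\eta(e)=\inf I_e\}$ plus a nonnegative measure on $\{\eta(e)=\sup I_e\}$. Consequently, for any two solutions,
\begin{equation}\label{diss}
D(e)=(\eta(e)-\eta'(e))\,d(A(e)-A'(e))
\end{equation}
is a nonnegative measure. We call it the {\em dissipation}.

\begin{theorem}\label{main}
Let $u\in U$.
\begin{itemize}
\item[a)] There is a strong stationary solution with tilt $u$. Write its gradient as $F_u(W)$, and let $\mu_u$ be the law of the gradient at time $0$.
\item[b)] Every stationary solution with tilt $u$ satisfies $\eta=F_u(W)$ a.s.
\item[c)] If a stationary solution has a random tilt $v\in U$, then the law of $\eta_0$ is the mixture $E[\mu_v]$.
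\end{itemize}
\end{theorem}

\begin{remark}
This is a one force--one solution principle of the kind proved for the Burgers equation by \citet*{EKMS00}. No adaptedness is assumed in (b). The two first moments in Definition \ref{soldef} replace the second moment assumed by \citet{FS97}.
\end{remark}

A law on gradient fields is {\em Gibbs} if, for every box $\Lambda$, given the heights off $\Lambda$ up to an additive constant, the heights in $\Lambda$ have density proportional to $\exp(-\sum V_e(\nabla\phi(e)))$. The sum is over the edges that meet $\Lambda$. On the torus $\T_N=(\Z/N\Z)^d$, we write $\phi=\ell_u+\xi$ with $\xi$ periodic and set
\[H_N(\xi)=\sum_{x\in\T_N}\sum_iV_i(u_i+\nabla\xi(x,i)).\]
The torus Gibbs measure is the law of $\nabla\phi$ when $\xi$ has density proportional to $e^{-H_N}$ on $\{\sum\xi=0\}$.

\begin{theorem}\label{gibbs}
For $u\in U$, the torus Gibbs measures converge weakly to $\mu_u$. This measure is Gibbs, has moments of all orders, and is a factor of an i.i.d.\ field. Every translation ergodic Gibbs measure with tilt $u$, under which $V_e(\eta(e))\in L^1$ and $\eta(e)\in L^p$ for some $p>d$, equals $\mu_u$. For the bead model, $\eta(e)\in L^1$ is enough.
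\end{theorem}

\begin{remark}
For isotropic potentials and for potentials of bounded domain, \citet{She05} proves uniqueness of ergodic Gibbs measures of minimal free energy by cluster swapping. The bead potential is in neither class. Our statements concern labeled beads, and we make no use of determinantal formulas.
\end{remark}

We turn to the dynamics out of equilibrium. Let $g$ be a function on the boundary of the {\em cell} $\{0,\ldots,L\}^d$, and define
\[f_L(g)=-\log\int\exp\Big(-\sum_{x\in\{0,\ldots,L-1\}^d}\sum_iV_i(\nabla\phi(x,i))\Big)\prod_{x\in\{1,\ldots,L-1\}^d}d\phi(x),\]
where $\phi=g$ on the boundary. The {\em surface tension} is $\sigma(v)=\lim_LL^{-d}f_L(\ell_v)$ for $v\in U$ (see Lemma \ref{cell}). It is extended to $\bar U$ by lower semicontinuity and is $+\infty$ off $\bar U$. For $h\in L^2(\T^d)$, $\T^d=(\R/\Z)^d$, let
\[\Sigma(h)=\sup_\rho\int_{\T^d}\sigma(u+\nabla(h*\rho))\,d\theta,\]
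where $\rho$ ranges over the smooth probability densities. By the inequalities of Jensen and Fatou, $\Sigma$ is convex and lower semicontinuous, and it equals $\int\sigma(u+\nabla h)$ on $W^{1,1}$. Hence $\partial_th\in-\frac12\partial\Sigma(h)$ defines a contraction semigroup on the closure of $\{\Sigma<\infty\}$ \citep{Bre73}. This is the variational form of the equation
\[\partial_th=\tfrac12\dv\big[(D\sigma)(u+\nabla h)\big].\]

On $\T_N$, the dynamics is the solution of $d\xi+\frac12\partial H_N(\xi)\,dt\ni dW$. It exists and is pathwise unique for every initial condition with $u+\nabla\xi_0\in\bar U$ \citep{Cep95}. In Example \ref{bead} it is normally reflecting Brownian motion in a polyhedron. Set $h^N_t(\theta)=N^{-1}\xi_{N^2t}(\lfloor N\theta\rfloor)$, and let $\|\cdot\|$ be the norm of $L^2(\T^d)$.

\begin{theorem}\label{hydro}
Let $u\in U$, and suppose that $E\|h^N_0-h_0\|^2\to0$ for some $h_0\in L^2(\T^d)$. Then for every $t\geq0$,
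\[E\|h^N_t-h_t\|^2\to0,\]
where $h$ is the solution of $\partial_th\in-\frac12\partial\Sigma(h)$ starting from $h_0$.
\end{theorem}

\begin{remark}
The initial law may be singular, and the initial profile may have frozen regions. We give no rate of convergence, and we do not address the conjecture of \citet{CGT26} on equilibrium fluctuations.
\end{remark}

\citet{FS97} compare two solutions driven by the same noise, and for them the dissipation controls $|\eta-\eta'|^2$. Here it controls no norm, and there is no Brascamp--Lieb inequality to show that a limit of torus measures has a deterministic tilt. We instead take two copies of such a limit that are conditionally independent given the noise, as in \citet{YW71} and \citet{Kur14}. Their mean dissipation is twice the difference between the work done by the forces in the solution and the work done in its conditional expectation given the noise. The first is at most one and the second is exactly one, so the dissipation vanishes. A rigidity argument then shows that the copies agree. Theorem \ref{hydro} is proved independently in Section \ref{hyd}.

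\section{Existence of weak stationary solutions}\label{exist}

Adding an affine function to $V_i$ changes neither the dynamics nor the Gibbs measures, and it changes $\Sigma$ by a constant. By Condition \ref{cnd}, the Legendre transform of $V_i$ is finite on an open interval. We may therefore assume that, for some $c_0>0$,
\begin{equation}\label{coer}
V_i(s)\geq c_0|s|.
\end{equation}
Fix $u\in U$ and $r>0$ with $[u_i-r,u_i+r]\subset I_i$ for all $i$. Constants denoted by $C$ do not depend on the approximation parameters.

Let $V_i^n(s)=\min_z\{V_i(z)+\frac n2(s-z)^2\}$. These functions are convex and nonnegative, have Lipschitz derivatives, and increase to $V_i$. They satisfy $V_i^n(s)\geq c_0|s|-C$. Comparing $s$ with $u_i\pm r$ by convexity gives
\begin{equation}\label{slack}
(s-u_i)(V^n_i)'(s)\geq V_i^n(s)+r|(V_i^n)'(s)|-C.
\end{equation}

Take any $n=n_N\to\infty$, and solve (\ref{sde}) on $\T_N$ with the potentials $V^n_i$. The mean zero part of $\xi$ is a reversible diffusion, which we take to be stationary on $\R$. Let $(\phi^N,A^N,W^N)$ be the extension to $\Z^d$, normalized by $\phi^N_0(0)=0$.

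\begin{lemma}\label{weak}
Every subsequence has a further subsequence along which $(\eta^N,W^N)$ converges in law to a pair $(\eta,W)$ belonging to a stationary solution with the following properties.
\begin{itemize}
\item[a)] For each $t$, the restriction of $(\eta,dA,dW)$ to times up to $t$ is independent of the increments of $W$ after $t$.
\item[b)] The finite dimensional marginals of $\eta_0$ are log-concave, $E\eta_0(e)=u_e$, and $EV_e(\eta_0(e))<\infty$.
\item[c)] $E\sup_{0\leq t\leq\tau}|\eta_t(e)-\eta_0(e)|^4\leq C\tau^2$.
\item[d)] $(\eta(e)-u_e)\,dA(e)\geq-C\,dt$, and
\[\sum_iE\int_0^1(\eta_t(0,i)-u_i)\,dA_t(0,i)\leq1.\]
\end{itemize}
\end{lemma}

\begin{proof}
Integration by parts on the $(N^d-1)$-dimensional space of mean zero fields, together with translation invariance, gives
\begin{equation}\label{equi}
\sum_iE\big[(\eta^N_0(0,i)-u_i)(V_i^n)'(\eta^N_0(0,i))\big]=1-N^{-d}.
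\end{equation}
By (\ref{slack}),
\begin{equation}\label{apriori}
E\big[|\eta^N_0(e)|+V^n_e(\eta^N_0(e))+|(V^n_e)'(\eta^N_0(e))|\big]\leq C.
\end{equation}
By reversibility, an increment of a coordinate of the mean zero part of $\xi$ is half the sum of a forward and a backward martingale increment \citep{LZ88}. Both martingales are Brownian motions with variance parameter at most one, and the mean of $\xi$ is a Brownian motion as well. Hence
\begin{equation}\label{lz}
E\sup_{s\leq t\leq s+\tau}|\phi^N_t(x)-\phi^N_s(x)|^4\leq C\tau^2.
\end{equation}

It follows that $(\phi^N,W^N)$ is tight for locally uniform convergence. The positive and negative parts of $dA^N(e)$ are tight for vague convergence. Pass to a subsequence and a Skorohod representation. In the limit we obtain continuous $\phi$ and $W$ and signed measures $\alpha(e)$, with $E|\alpha(e)|([0,1])\leq C$ and $d\phi=\frac12\dv\alpha+dW$. The law of $(\eta,\alpha,dW)$ is translation invariant, and (a) passes to the limit.

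For $z\in I_e$, convexity gives
\[(z-\eta^N(e))\,dA^N(e)\leq\big(V_e(z)-V^n_e(\eta^N(e))\big)\,dt.\]
Integrate against a nonnegative continuous function of compact support. Since $\liminf V_e^n(\eta_t^N(e))\geq V_e(\eta_t(e))$, Fatou's lemma gives local integrability of $V_e(\eta(e))$ and (\ref{vi}) for $\alpha$. In the same way, (d) for $\alpha$ follows from (\ref{equi}) by applying Fatou's lemma to the nonnegative measures $(\eta^N(e)-u_e)\,dA^N(e)+C\,dt$.

Since $\dv\alpha$ has no atoms, the purely atomic part of $\alpha$ is divergence free. Let $dA$ be $\alpha$ with its atoms removed. The equation and (\ref{vi}) still hold. So does (d), because by (\ref{vi}) with $z=u_e$, the atoms of $(\eta(e)-u_e)\alpha(e)$ are nonnegative.

Part (c) follows from (\ref{lz}). Log-concavity is preserved by linear maps and by weak limits, and all moments of a log-concave variable are controlled by its first absolute moment \citep{Bor74}. Since $E\eta^N_0(e)=u_e$, (b) follows from (\ref{apriori}).
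\end{proof}

At this point we know only that the tilt has mean $u$. Log-concavity nevertheless identifies the support of the gradient. Below, $\med$ is the median of three numbers. Since $\med$ is monotone and commutes with adding constants, the gradient of $\med(f_1,f_2,f_3)$ on an edge lies in the convex hull of the three gradients.

\begin{lemma}\label{supp}
Let $\eta$ be as in Lemma \ref{weak}, let $e$ be an edge, and let $V_e(s)<\infty$. There are $c>0$ and compact sets $K_{e'}\subset I_{e'}$ such that, for all small $\rho>0$, the event
\[E_\rho=\{|\eta_0(e)-s|\leq\rho,\ \eta_0(e')\in K_{e'}\mbox{ for all edges }e'\neq e\mbox{ that meet }e\}\]
has probability at least $c\rho$. In particular, the support of $\eta_0(e)$ is $\bar I_e$.
\end{lemma}

\begin{proof}
Take $e=(0,i)$. Let $s_1=s$ if $s\in I_i$, and otherwise take $s_1\in I_i$ close to $s$. With $b(x)=(M-r|x|_\infty)_+$ and $M$ large, consider
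\[\ell_u+\med\big(-b,\ (s_1-u_i)x_i,\ b\big),\]
and add $s-s_1$ to its value at ${\bf e}_i$. The resulting function $\chi$ equals $\ell_u$ off a box $\Lambda$ containing $e$. It satisfies $\nabla\chi(e)=s$ and $\nabla\chi(e')\in I_{e'}$ for every other edge.

Fix $y_0$ in the outer boundary $\partial\Lambda$, and normalize heights by $\phi(y_0)=\ell_u(y_0)$. For small $\epsilon>0$, let $G$ be the event that $|\phi-\ell_u|<\epsilon$ on $\partial\Lambda$. The support of a log-concave law is closed and convex, so it contains the mean. Thus $G$ has positive probability in the limit. Since $G$ is open, its probability under the approximating laws is bounded below for large $N$.

On the torus, condition on the heights off $\Lambda$, and suppose that $G$ occurs. The normalizing constant of the conditional density is at most $C$, since $V_i^n(s)\geq c_0|s|-C$. The energy is at most $C$ on the set
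\[\{|\phi-\chi|\leq\epsilon\mbox{ on }\Lambda,\ \nabla\phi(e)\in I_e\cap[s-\rho,s+\rho]\},\]
and this set has volume at least a constant times $\rho$. This gives the bound for the approximating laws. It passes to the limit because $E_\rho$ is closed.
\end{proof}

\section{Dissipation}

The first lemma is a version of (\ref{equi}) in infinite volume. It uses only the linear part of the equation and only first moments.

\begin{lemma}\label{energy}
Let $\kappa\in\{0,1\}$ and $d\zeta=\frac12\dv dJ+\kappa\,dW$, where each $J(e)$ is continuous with locally finite variation. Put $\gamma=\nabla\zeta$. Assume that the law of $(\gamma,dJ,dW)$ is translation invariant, that $E|\gamma_0(e)|$ and $E|dJ(e)|([0,1])$ are finite, and that $\gamma_0$ has tilt zero. If $\kappa=1$, assume also that $\gamma$ is $\{{\cal W}_t\}$-adapted. Let
\[m^\pm=\sum_iE\big[(\gamma(0,i)\,dJ(0,i))^\pm([0,1])\big]\in[0,\infty].\]
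Then $m^+=m^-+\kappa$.
\end{lemma}

\begin{proof}
Let $\zeta^k(x)$ be the average of $\zeta_0$ over $x+\{1,\ldots,k\}^d$. Then $E|\zeta^k(x)-\zeta_0(x)|\leq Ck$, and $E|\nabla\zeta^k(e)|\to0$ as $k\to\infty$ by the ergodic theorem. Hence
\begin{equation}\label{sublin}
E|\zeta_0(x)-\zeta_0(y)|=o(|x-y|)\quad\mbox{as }|x-y|\to\infty.
\end{equation}
Let $\Lambda=\{1,\ldots,L\}^d$, and let $\hat\zeta_t$ be $\zeta_t$ minus its average over $\Lambda$. This is a function of $\gamma_t$, so it is stationary in time. The mean oscillation of $\hat\zeta(x)$ on $[0,1]$ is bounded uniformly in $L$. By (\ref{sublin}), we can therefore choose $R=o(L)$ with
\begin{equation}\label{good}
\max_{x\in\Lambda}P\Big\{\sup_{0\leq t\leq1}|\hat\zeta_t(x)|>R\Big\}\to0.
\end{equation}

Take $\psi\in C^2(\R)$ with $0\leq\psi''\leq1$, $\psi''=1$ on $[-R,R]$, and $|\psi'|\leq2R$. Apply It\^o's formula to $\sum_{x\in\Lambda}\psi(\hat\zeta_t(x))$ on $[0,1]$, sum by parts, and take expectations. The $O(L^{d-1})$ edges that leave $\Lambda$ contribute $O(RL^{d-1})$. So does the finite variation part of the average, which involves only those edges. By stationarity,
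\[\sum_{e\subset\Lambda}E\int_0^1\nabla[\psi'(\hat\zeta_t)](e)\,dJ_t(e)=\kappa(1-L^{-d})\sum_{x\in\Lambda}E\int_0^1\psi''(\hat\zeta_t(x))\,dt+O(RL^{d-1}).\]
By (\ref{good}), the right side is $(\kappa+o(1))L^d$.

On the left, $\nabla[\psi'(\hat\zeta_t)](e)=\theta_t(e)\gamma_t(e)$, where $0\leq\theta_t(e)\leq1$, and $\theta_t(e)=1$ if $|\hat\zeta_t|\leq R$ at both ends of $e$. The quantities
\[S_L^\pm=L^{-d}\sum_{e\subset\Lambda}E\int_0^1\theta_t(e)\,(\gamma_t(e)\,dJ_t(e))^\pm\]
are finite, and $S_L^+=S_L^-+\kappa+o(1)$. The masses $(\gamma(e)\,dJ(e))^\pm([0,1])$ are identically distributed over the edges in a given direction. Hence (\ref{good}) implies $S_L^\pm\to m^\pm$, whether or not $m^\pm$ is finite.
\end{proof}

When the potential has flat pieces, zero dissipation does not immediately make two solutions equal. It does freeze their difference.

\begin{lemma}\label{rigid}
Let $(\phi,A,W)$ and $(\phi',A',W)$ be stationary solutions that are jointly translation invariant, and suppose that $D(e)=0$ for all $e$. Then $c=\eta_t-\eta'_t$ does not depend on $t$.

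On the event $\{c(e)\neq0\}$, $V_e$ is affine on the interior of the smallest interval containing the ranges of $\eta(e)$ and $\eta'(e)$, and $dA(e)=a\,dt$, where $a$ is its slope there.
\end{lemma}

\begin{proof}
Put $\delta=\phi-\phi'$ and $J=A-A'$, so that $d\delta=\frac12\dv dJ$. For a fixed sample point, choose a finite measure $m$ on $[0,1]$ dominating all the $|dJ(e)|$. Let $g_t(x)\in\{-1,0,1\}$ be the sign of the density of $d\delta(x)$ with respect to $m$.

Suppose that $e$ joins $x$ to $y$. Since $D(e)=0$, the measure $dJ(e)$ is carried by $Z=\{t:\delta_t(x)=\delta_t(y)\}$. A continuous function of finite variation has no variation on its zero set, so $d\delta(x)=d\delta(y)$ on $Z$. Therefore $g(x)=g(y)$ almost everywhere for $|dJ(e)|$. Summing by parts over a box $\Lambda$, the interior edges drop out:
\[\sum_{x\in\Lambda}|d\delta(x)|([0,1])=\frac12\sum_{x\in\Lambda}\int_0^1g_t(x)\dv dJ_t(x)\leq\frac12\sum_{e\ {\rm leaving}\ \Lambda}|dJ(e)|([0,1]).\]
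Take expectations, divide by $|\Lambda|$, and let $\Lambda$ increase to $\Z^d$. This shows that $\delta$, and hence $c$, is constant in time.

If $c(e)\neq0$, then $dA(e)=dA'(e)$. The two gradients are never at the same endpoint of $I_e$, so this measure has no singular part. For almost every $t$, its density $a_t$ is a subgradient of $V_e$ at both $\eta_t(e)$ and $\eta'_t(e)$. Thus $V_e$ is affine with slope $a_t$ between these points. The intervals between them have length $|c(e)|$ and move continuously, so those at nearby times overlap. Hence $a_t$ is constant.
\end{proof}

\section{Strong solutions and uniqueness}

\begin{proof}{\bf[of Theorem \ref{main}]}
Let $(\phi,A,W)$ be given by Lemma \ref{weak}. Let $(\phi',A')$ be a second copy, conditionally independent of $(\phi,A)$ given $W$. The two copies are jointly translation invariant. Using a regular conditional distribution, define
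\[\bar\phi=E[\phi\,|\,W],\qquad\bar A=E[A\,|\,W],\qquad\bar\eta=\nabla\bar\phi,\]
with $A_0=0$. By dominated convergence these processes are continuous, and $d\bar\phi=\frac12\dv d\bar A+dW$.

Lemma \ref{weak}(a) is the compatibility condition of \citet{Kur14}. By Lemmas 2.4 and 2.12 of that paper, conditioning a functional of the past up to time $t$ on all of $W$ is the same as conditioning it on ${\cal W}_t$. Thus $\bar\eta$ and the increments of $\bar A$ are adapted. Also, $\bar\eta$ is an equivariant function of $W$, so it is ergodic under spatial translations and has tilt $u$.

\medskip\noindent{\em The dissipation vanishes.} Given $W$, the variables $\sup_{[0,1]}|\eta(e)|$ and $|dA'(e)|([0,1])$ are independent and have finite means. We may therefore expand (\ref{diss}) to obtain, as measures,
\begin{equation}\label{cond}
\tfrac12E[D(e)\,|\,W]=E[(\eta(e)-u_e)\,dA(e)\,|\,W]-(\bar\eta(e)-u_e)\,d\bar A(e).
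\end{equation}
Since $D(e)\geq0$, Lemma \ref{weak}(d) shows that the positive part of $(\bar\eta(e)-u_e)\,d\bar A(e)$ has finite mean on $[0,1]$. Lemma \ref{energy}, with $\zeta=\bar\phi-\ell_u$, $J=\bar A$ and $\kappa=1$, then gives
\[\sum_iE\int_0^1(\bar\eta_t(0,i)-u_i)\,d\bar A_t(0,i)=1.\]
By (\ref{cond}) and Lemma \ref{weak}(d), $\sum_iE[D(0,i)([0,1])]\leq0$. Hence $D=0$.

\medskip\noindent{\em The solution is strong.} By Lemma \ref{rigid}, $\eta_t-\eta_0=\eta'_t-\eta'_0$. The two sides are conditionally independent given $W$, so both equal $\bar\eta_t-\bar\eta_0$. Fix $e$. Then
\[\eta_t(e)=\bar\eta_t(e)+b,\qquad\eta_t'(e)=\bar\eta_t(e)+b',\]
where $b$ and $b'$ do not depend on $t$. For bounded $f$, $E[f(b)\,|\,W]$ is invariant under time shifts of the increments of $W$, so it is constant. Hence $b$ and $b'$ are i.i.d.\ and independent of $W$, and $b'$ is independent of $(\phi,A,W)$.

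Suppose that $b$ is not a constant. The process $\bar\eta(e)$ is continuous and ergodic in time. Its range is therefore almost surely dense in the support $S$ of $\bar\eta_0(e)$, and $S$ is an interval. By Lemma \ref{rigid}, almost surely on $\{b<b'\}$, $V_e$ is affine on the interior of $S+[b,b']$. Let $b$ and $b'$ approach the two ends of their support. Since $\eta_0(e)$ has support $\bar I_e$ by Lemma \ref{supp}, $V_e$ is affine on $I_e$, with slope $a$, say. Given $(\phi,A,W)$, the event $\{b'\neq b\}$ has positive probability. Lemma \ref{rigid} therefore also gives $dA(e)=a\,dt$ a.s.

By Condition \ref{cnd}, $I_e$ has a finite endpoint $s$. We may suppose that it is the left endpoint, and $V_e(s)<\infty$ by lower semicontinuity. We show that the gradient crosses $s$ with positive probability.

Let $e$ join $x$ to $y$, and let $E_\rho$ be as in Lemma \ref{supp}. Choose $\epsilon>0$ so that the closed $\epsilon$-neighborhood of each $K_{e'}$ lies in $I_{e'}$. Let $B$ be the event that, on some edge $e'\neq e$ meeting $e$, the gradient moves by more than $\epsilon$ during $[0,\rho^2]$. By Lemma \ref{weak}(c), $P(B)\leq C\rho^4$. On $E_\rho\setminus B$, all the forces acting on $x$ and $y$ during $[0,\rho^2]$ have bounded densities. Thus
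\[\eta_{\rho^2}(e)\leq s+\rho+C\rho^2+Z,\]
where $Z$ is the increment of $W(y)-W(x)$ over $[0,\rho^2]$. The event $\{Z\leq-3\rho\}$ is independent of $E_\rho$ and has a probability $c'>0$ that does not depend on $\rho$. For small $\rho$, we obtain
\[P\{\eta_{\rho^2}(e)<s\}\geq cc'\rho-C\rho^4>0,\]
which is impossible.

Hence $b$ is constant. It has mean zero, so $\eta=\bar\eta$. Since (\ref{vi}) is linear in $A$ for given $\eta$, it holds for $\bar A$. Thus $(\bar\phi,\bar A,W)$ is a strong stationary solution with tilt $u$, which proves (a).

\medskip\noindent{\em Uniqueness.} Now let $(\phi',A',W)$ be any stationary solution with tilt $u$, and let $(\phi,A,W)$ be the strong solution driven by the same $W$. They are jointly translation invariant. Lemma \ref{energy} applies to $\zeta=\phi-\phi'$ and $J=A-A'$, with $\kappa=0$ and $m^-=0$. Hence $D=0$, and by Lemma \ref{rigid}, $c=\eta-\eta'$ is constant in time.

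By ergodicity and Lemma \ref{supp}, the range of $\eta(e)$ is almost surely dense in $\bar I_e$. If $P\{c(e)\neq0\}>0$, then Lemma \ref{rigid} shows that $V_e$ is affine on $I_e$, so $I_e$ has a finite endpoint. Since $\eta_t(e)-c(e)\in\bar I_e$ for all $t$, we have $c(e)\leq0$ a.s.\ if this is the left endpoint, and $c(e)\geq0$ a.s.\ if it is the right endpoint. But $Ec(e)=0$. Hence $c(e)=0$ a.s., which proves (b).

For (c), the tilt $v$ is invariant under spatial translations. It is also invariant under time shifts, because $\eta_t-\eta_0$ is the gradient of a translation invariant integrable field. By ergodicity of the noise, $v$ is independent of $W$. Conditionally on $v$, we therefore have a stationary solution with deterministic tilt, and (b) applies.
\end{proof}

\begin{proof}{\bf[of Theorem \ref{gibbs}]}
We have shown that every limit in Lemma \ref{weak} has tilt $u$, so $\eta^N_0$ converges in law to $\mu_u$. For fixed $N$, the torus measures for $V^n$ converge in total variation to the torus Gibbs measure as $n\to\infty$. Choosing $n_N$ large enough gives the first assertion. The moments are finite by log-concavity, and $\eta_0$ is an equivariant function of the i.i.d.\ paths $W(x)$.

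The law of $\eta_0(e)$ is log-concave with mean in $I_e$, so it does not charge the endpoints of $I_e$. Hence the normalizing constant of the Gibbs kernel in a box is positive $\mu_u$-a.s. By dominated convergence, the kernel is continuous in the boundary condition wherever this constant is positive. The Gibbs property therefore passes to the limit.

Let $\mu$ be another ergodic Gibbs measure as in the statement, and let $\phi^0$ be a height function whose gradient has law $\mu$. Then
\begin{equation}\label{unif}
\max_{|x|_\infty\leq N}|\phi^0(x)-\phi^0(0)-u\cdot x|=o(N)\quad\mbox{in probability}.
\end{equation}
If the gradient is in $L^p$ with $p>d$, this is the ergodic theorem for cocycles of \citet{BD91}. For the bead model, it follows from (\ref{sublin}) on a grid of mesh $\epsilon N$, because $\phi^0$ is monotone. In that case $V_e(\eta(e))$ is integrable automatically.

We construct a stationary solution with marginal $\mu$. Let $\Lambda=\{-N,\ldots,N\}^d$, and normalize $\phi^0$ to equal $\ell_u$ at one point of $\partial\Lambda$. Condition on the event that $|\phi^0-\ell_u|\leq rN/2$ on $\partial\Lambda$, whose probability tends to one. Freeze the heights off $\Lambda$, and run the stationary reversible dynamics $\phi$ for $V^n$ in $\Lambda$. Choose $n=n_N\to\infty$ so large that the law of $\nabla\phi_0$ is within $o(1)$ of $\mu$ in total variation. Put
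\[b(x)=r(|x|_\infty-N/2)_+,\qquad g=\med(\ell_u-b,\ \phi^0,\ \ell_u+b).\]
Then $g=\phi^0$ on $\partial\Lambda$, $g=\ell_u$ on $\{|x|_\infty\leq N/2\}$, and $V_e(\nabla g(e))\leq V_e(\nabla\phi^0(e))+C$. Taking $\phi$ conditionally independent of $\phi^0$ given the frozen heights, integration by parts gives
\[E\sum_{e\ {\rm meeting}\ \Lambda}\big(\nabla\phi_0(e)-\nabla g(e)\big)(V_e^n)'(\nabla\phi_0(e))=|\Lambda|.\]
By convexity, each term is at least $-V_e(\nabla g(e))$. In the inner box, (\ref{slack}) applies. Hence the average of $E|(V^n_e)'(\nabla\phi_0(e))|$ over the inner box is bounded.

Translate the system by a vector chosen uniformly from $\{|x|_\infty\leq N/4\}$. The gradients at time $0$ are tight, the mean forces are bounded, and (\ref{lz}) holds. The compactness argument in the proof of Lemma \ref{weak} now gives a stationary solution for which $\eta_0$ has law $\mu$. By Theorem \ref{main}, $\mu=\mu_u$.
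\end{proof}

\section{Surface tension and the hydrodynamic limit}\label{hyd}

The law of the torus dynamics is a Wasserstein gradient flow, so it is enough to find the limit of the free energy. This approach to scaling limits is due to \citet{SS04}; see \citet*{ASZ09} for log-concave measures and \citet{Fat16} for particle systems. With hard constraints, the difficulty is that configurations in neighboring cells cannot be joined by cutting them off. We use convexity in the boundary condition instead. The normalization (\ref{coer}) remains in force.

\begin{lemma}\label{cell}
The function $f_L$ is convex, is unchanged by adding constants, and satisfies $f_L\geq-CL^d$. For compact $K\subset U$, there are $C$ and $r_K>0$ such that
\begin{equation}\label{lip}
f_L(\ell_v)\leq CL^d,\qquad|f_L(\ell_v+w)-f_L(\ell_v)|\leq CL^d|w|_\infty
\end{equation}
for $v\in K$ and $|w|_\infty\leq r_K$. The functions $\sigma_L(v)=L^{-d}f_L(\ell_v)$ converge locally uniformly on $U$.
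\end{lemma}

\begin{proof}
Convexity is the theorem of \citet{Pre73}. For the lower bound, keep only the edges $(x-{\bf e}_1,1)$ with $x$ interior, and use (\ref{coer}). Restricting the integral to $|\phi-\ell_v|\leq2r_K$, with $r_K$ small, gives $f_L(\ell_v+w)\leq CL^d$ for $|w|_\infty\leq2r_K$. A bounded convex function on a ball is Lipschitz on the ball of half the radius, which gives (\ref{lip}).

Pack a cell of side $L'$ with $\lfloor L'/L\rfloor^d$ cells of side $L$. Restrict the heights not interior to a small cell to lie within $1/L$ of $\ell_v$. By (\ref{lip}), for large $L$,
\[\limsup_{L'\to\infty}\sigma_{L'}(v)\leq\sigma_L(v)+CL^{-1}\log L.\]
Hence $\sigma_L(v)$ converges. The convergence is locally uniform by convexity.
\end{proof}

For a law $\nu$ on $\R^{\T_N}$ with finite second moment, define
\[{\cal F}_N(\nu)=N^{-d}\Big(\int H_N\,d\nu-\ent(\nu)\Big),\]
where $\ent$ is the differential entropy. We identify $\xi$ with the step function $h^N(\theta)=N^{-1}\xi(\lfloor N\theta\rfloor)$, so that $\|h^N\|^2=N^{-d-2}|\xi|^2$.

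\begin{lemma}\label{gamma}
\begin{itemize}
\item[a)] If $g$ is smooth and $u+\nabla g\in U$ everywhere, there are laws $\nu_N$ with $E_{\nu_N}\|h^N-g\|^2\to0$ and ${\cal F}_N(\nu_N)\to\Sigma(g)$.
\item[b)] If $E_{\nu_N}\|h^N\|^2$ is bounded and $E_{\nu_N}h^N\to m$ weakly in $L^2(\T^d)$, then $\liminf{\cal F}_N(\nu_N)\geq\Sigma(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $L=\lfloor(\log N)^2\rfloor$, and pack $\T_N$ with $\lfloor N/L\rfloor^d$ cells. Let $G$ be the set of sites not interior to a cell. Then $|G|\log N=o(N^d)$. Let $H'$ be the energy of the $o(N^d)$ edges that belong to no cell. By the chain rule for entropy and the Gibbs variational principle,
\begin{equation}\label{chain}
N^d{\cal F}_N(\nu)\geq\sum_{{\rm cells}\ Q}Ef_L(\phi|_{\partial Q})+EH'-\ent(\xi|_G),
\end{equation}
with equality if the conditional law of $\xi$ given $\xi|_G$ is the Gibbs law.

Suppose that $g_N\to g$ in $C^2$ and $u+\nabla g\in U$. On the cell with corner $x$, the function $\ell_u+Ng_N(\cdot/N)$ is affine up to an error $O(L^2/N)$. By Lemma \ref{cell}, its boundary values satisfy
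\begin{equation}\label{local}
L^{-d}f_L=\sigma(u+\nabla g(x/N))+o(1),
\end{equation}
uniformly in $x$. This remains true if they are perturbed by $o(1)$.

For (a), let $\xi(x)$, $x\in G$, be independent and uniform on $Ng(x/N)+[-1/N,1/N]$, and use the Gibbs law in the cells. Equality in (\ref{chain}) and (\ref{local}) give ${\cal F}_N(\nu_N)\to\Sigma(g)$. Let $S$ be the sum of $|\nabla\phi|$ over the edges of a cell. By (\ref{coer}) and (\ref{lip}), $Ee^{c_0S/2}\leq e^{CL^d}$. Hence $E|\xi(x)-Ng(x/N)|^2\leq CL^{2d}=o(N^2)$ for every $x$.

For (b), we may assume that ${\cal F}_N(\nu_N)<\infty$. Comparison with a Gaussian law gives $\ent(\xi|_G)\leq C|G|\log N$. In (\ref{chain}), drop $H'\geq0$, apply Jensen's inequality to $f_L$, and average over all translates of the packing. This gives
\[{\cal F}_N(\nu_N)\geq(1-o(1))\,\Phi_N(E\xi)-o(1),\]
where
\[\Phi_N(\xi)=N^{-d}\sum_{x\in\T_N}L^{-d}f_L\big((\ell_u+\xi)(x+\cdot)\big).\]
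The function $\Phi_N$ is convex, bounded below and translation invariant.

Fix a smooth probability density $\rho$. Let $g_N=(Eh^N)*\rho$ and $g=m*\rho$, so that $g_N\to g$ in $C^2$. The field $Ng_N(\cdot/N)$ is a convex combination of translates of $E\xi$. Consequently, for $0<\epsilon<1$,
\[\Phi_N\big((1-\epsilon)Ng_N(\cdot/N)\big)\leq(1-\epsilon)\Phi_N(E\xi)+\epsilon\,\sigma_L(u).\]
Since $u+\nabla E\xi\in\bar U$, we have $u+\nabla g\in\bar U$, and so $u+(1-\epsilon)\nabla g\in U$. By (\ref{local}), the left side converges to $\Sigma((1-\epsilon)g)$. Let $\epsilon\to0$, and take the supremum over $\rho$.
\end{proof}

If $u+\nabla h\in\bar U$ in the sense of distributions and $\rho_k$ is an approximate identity, then
\begin{equation}\label{recover}
h_k=(1-1/k)\,h*\rho_k
\end{equation}
is admissible in Lemma \ref{gamma}(a), converges to $h$, and satisfies $\limsup\Sigma(h_k)\leq\Sigma(h)$. In particular, the profile $h_0$ in Theorem \ref{hydro} lies in the closure of $\{\Sigma<\infty\}$.

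\medskip
\begin{proof}{\bf[of Theorem \ref{hydro}]}
Let $\nu^N_t$ be the law of $h^N_t$, and let $d_2$ be the quadratic Wasserstein distance on laws in $L^2(\T^d)$. It\^o's formula and the convexity of $H_N$ give $E\|h^N_t\|^2\leq E\|h^N_0\|^2+Ct$. For $0\leq s<t$ and any law $\nu$ with ${\cal F}_N(\nu)<\infty$,
\begin{equation}\label{evi}
d_2^2(\nu^N_t,\nu)-d_2^2(\nu_s^N,\nu)\leq(t-s)\big({\cal F}_N(\nu)-{\cal F}_N(\nu^N_t)\big).
\end{equation}
For a convex Hamiltonian with Lipschitz gradient, this is the evolution variational inequality for the Fokker--Planck equation, combined with the decrease of the free energy \citep[Theorem 11.2.8]{AGS08}. To obtain it here, start the dynamics for the Moreau envelopes of $H_N$ from $\nu^N_s$. These processes have bounded second moments and converge in law to the dynamics for $H_N$ \citep{Cep95}. The envelopes increase to $H_N$, so (\ref{evi}) follows by lower semicontinuity.

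Fix $t>0$ and an arbitrary subsequence. Pass to a further subsequence such that, for every rational multiple $s\geq0$ of $t$, $Eh^N_s$ converges weakly to some $m_s$ and $E\|h^N_s\|^2$ converges. Then
\[\Delta(s,g)=\lim E\|h^N_s-g\|^2=\|m_s-g\|^2+q_s,\]
where $q_s\geq0$ does not depend on $g$, $m_0=h_0$, and $q_0=0$. Apply (\ref{evi}) to the laws in Lemma \ref{gamma}(a), and then use Lemma \ref{gamma}(b) and (\ref{recover}). For such times $s<s'$ and every $g$ with $\Sigma(g)<\infty$, we obtain
\begin{equation}\label{limevi}
\Delta(s',g)-\Delta(s,g)\leq(s'-s)\big(\Sigma(g)-\Sigma(m_{s'})\big).
\end{equation}

We conclude with the recursion of \citet{CL71}. Choose $g_0$ with $K=\Sigma(g_0)-\inf\Sigma<\infty$, and put $\epsilon=\|g_0-h_0\|$ and $\tau=t/n$. Let $g_k$ minimize $\tau\Sigma(g)+\|g-g_{k-1}\|^2$. By strong convexity, for every $m$,
\begin{equation}\label{prox}
\tau\Sigma(g_k)+\|g_k-g_{k-1}\|^2+\|m-g_k\|^2\leq\tau\Sigma(m)+\|m-g_{k-1}\|^2.
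\end{equation}
Set $a_{j,k}=\Delta(j\tau,g_k)$. Combining (\ref{limevi}) with (\ref{prox}) for $m=m_{j\tau}$ gives
\[a_{j,k}\leq\tfrac12(a_{j-1,k}+a_{j,k-1}),\qquad j,k\geq1.\]
By (\ref{limevi}), $a_{j,0}\leq\epsilon^2+Kj\tau$. By (\ref{prox}) with $m=g_{k-1}$ and the Cauchy--Schwarz inequality, $\|g_k-g_0\|^2\leq Kk\tau$. Hence $a_{0,k}\leq2\epsilon^2+2Kk\tau$.

The function $(j-k)^2+j+k$ is the average of its values at $(j-1,k)$ and $(j,k-1)$. By induction and the concavity of the square root,
\[a_{j,k}\leq2\epsilon^2+2K\tau\sqrt{(j-k)^2+j+k}.\]
In particular, $\Delta(t,g_n)\leq2\epsilon^2+2Kt\sqrt{2/n}$. As $n\to\infty$, $g_n$ converges to the value at time $t$ of the gradient flow started from $g_0$ \citep{Bre73}, and this value is within $\epsilon$ of $h_t$. Since $\epsilon$ can be arbitrarily small, $\Delta(t,h_t)=0$. The original subsequence was arbitrary, so the theorem follows.
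\end{proof}

\begin{example}{\rm
For the bead model of Example \ref{bead}, the surface tension is known in closed form (see \citealp{JP24}):
\[\sigma(v_1,v_2)=-\log\Big(\frac{v_1+v_2}{\pi}\,\sin\frac{\pi v_1}{v_1+v_2}\Big)-1.\]
The formula is not used in our proofs. Theorem \ref{hydro} says that the rescaled bead positions $y=\ell_u+h$ solve $\partial_ty=\frac12\dv[(D\sigma)(\nabla y)]$ in the variational sense. The initial profile may be any monotone one, including one with jumps or with regions where the beads are jammed together. \hfill$\Box$}
\end{example}

\begin{thebibliography}{99}

\bibitem[Ambrosio et al.(2008)Ambrosio, Gigli, and Savar\'e]{AGS08}
L. Ambrosio, N. Gigli, and G. Savar\'e. {\em Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, second edition, 2008.

\bibitem[Ambrosio et al.(2009)Ambrosio, Savar\'e, and Zambotti]{ASZ09}
L. Ambrosio, G. Savar\'e, and L. Zambotti. Existence and stability for Fokker--Planck equations with log-concave reference measure. {\em Probab. Theory Related Fields}, 145:517--564, 2009.

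\bibitem[Armstrong and Dario(2024)]{AD24}
S. Armstrong and P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. {\em Electron. J. Probab.}, 29, 2024.

\bibitem[Boivin and Derriennic(1991)]{BD91}
D. Boivin and Y. Derriennic. The ergodic theorem for additive cocycles of $\Z^d$ or $\R^d$. {\em Ergodic Theory Dynam. Systems}, 11:19--39, 1991.

\bibitem[Borell(1974)]{Bor74}
C. Borell. Convex measures on locally convex spaces. {\em Ark. Mat.}, 12:239--252, 1974.

\bibitem[Boutillier(2009)]{Bou09}
C. Boutillier. The bead model and limit behaviors of dimer models. {\em Ann. Probab.}, 37:107--142, 2009.

\bibitem[Brezis(1973)]{Bre73}
H. Brezis. {\em Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem[Cannizzaro et al.(2026)Cannizzaro, Giles, and Toninelli]{CGT26}
G. Cannizzaro, H. Giles, and F. Toninelli. The dynamical bead model. arXiv:2610.25348, 2026.

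\bibitem[C\'epa(1995)]{Cep95}
E. C\'epa. \'Equations diff\'erentielles stochastiques multivoques. In {\em S\'eminaire de Probabilit\'es XXIX}, Lecture Notes in Math. 1613, pages 86--107. Springer, 1995.

\bibitem[Crandall and Liggett(1971)]{CL71}
M. G. Crandall and T. M. Liggett. Generation of semi-groups of nonlinear transformations on general Banach spaces. {\em Amer. J. Math.}, 93:265--298, 1971.

\bibitem[Dario(2024)]{Dar24}
P. Dario. Hydrodynamic limit for a class of degenerate convex $\nabla\varphi$-interface models. Preprint, 2024.

\bibitem[Deuschel et al.(2019)Deuschel, Nishikawa, and Vignaud]{DNV19}
J.-D. Deuschel, T. Nishikawa, and Y. Vignaud. Hydrodynamic limit for the Ginzburg--Landau $\nabla\phi$ interface model with non-convex potential. {\em Stochastic Process. Appl.}, 129:924--953, 2019.

\bibitem[E et al.(2000)E, Khanin, Mazel, and Sinai]{EKMS00}
W. E, K. Khanin, A. Mazel, and Ya. Sinai. Invariant measures for Burgers equation with stochastic forcing. {\em Ann. of Math.}, 151:877--960, 2000.

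\bibitem[Fathi(2016)]{Fat16}
M. Fathi. A gradient flow approach to large deviations for diffusion processes. {\em J. Math. Pures Appl.}, 106:957--993, 2016.

\bibitem[Funaki and Spohn(1997)]{FS97}
T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. {\em Comm. Math. Phys.}, 185:1--36, 1997.

\bibitem[Johnston and Prochno(2024)]{JP24}
S. G. G. Johnston and J. Prochno. The macroscopic shape of Gelfand--Tsetlin patterns and free probability. Preprint, 2024.

\bibitem[Kurtz(2014)]{Kur14}
T. G. Kurtz. Weak and strong solutions of general stochastic models. {\em Electron. Commun. Probab.}, 19, no. 58, 2014.

\bibitem[Lyons and Zheng(1988)]{LZ88}
T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\em Ast\'erisque}, 157--158:249--271, 1988.

\bibitem[Pr\'ekopa(1973)]{Pre73}
A. Pr\'ekopa. On logarithmic concave measures and functions. {\em Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

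\bibitem[Rost(1984)]{Ros84}
H. Rost. Diffusion de sph\`eres dures dans la droite r\'eelle: comportement macroscopique et \'equilibre local. In {\em S\'eminaire de Probabilit\'es XVIII}, Lecture Notes in Math. 1059, pages 127--143. Springer, 1984.

\bibitem[Sandier and Serfaty(2004)]{SS04}
E. Sandier and S. Serfaty. Gamma-convergence of gradient flows with applications to Ginzburg--Landau. {\em Comm. Pure Appl. Math.}, 57:1627--1672, 2004.

\bibitem[Sheffield(2005)]{She05}
S. Sheffield. Random surfaces. {\em Ast\'erisque}, 304, 2005.

\bibitem[Spohn(1993)]{Spo93}
H. Spohn. Interface motion in models with stochastic dynamics. {\em J. Statist. Phys.}, 71:1081--1132, 1993.

\bibitem[Yamada and Watanabe(1971)]{YW71}
T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. {\em J. Math. Kyoto Univ.}, 11:155--167, 1971.

\end{thebibliography}

\end{document}
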